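# Anti-de Sitter spacetimes in dimension 3+1: disconnected moduli spaces and non-geometric slices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moduli space of globally hyperbolic anti-de Sitter spacetimes over a closed hyperbolic 3-manifold can have arbitrarily many connected components. This answers a question of Barbot. The anti-de Sitter analogue of Scannell's classification of spacelike slices, as conjectured by Barbot et al., also fails in dimension 3+1. We determine exactly which geometric manifolds and graph manifolds occur as slices.

## 1. Introduction

Let $V=\mathbb R^{3,2}$, $\mathrm{AdS}=\{x\in V:\langle x,x\rangle=-1\}$, $G=SO_0(3,2)$ and $\mathfrak g=\mathfrak{so}(3,2)$. Throughout, $M$ is a closed, connected, orientable 3-manifold.

We call $M$ an *AdS slice* if it embeds, as a spacelike hypersurface with trivial normal bundle, in a Lorentzian 4-manifold of curvature $-1$. Equivalently, there are a *holonomy* $\rho:\pi_1M\to G$ and a $\rho$-equivariant spacelike immersion $\widetilde M\to\mathrm{AdS}$. Then $M$ is a Cauchy hypersurface of a maximal globally hyperbolic spacetime determined by $\rho$ [Me, Ba]. Let $\mathcal A(M)\subset\mathrm{Hom}(\pi_1M,G)/G$ be the moduli space of holonomies.

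The programme of Witten, Mess and Scannell asks which slices occur and what their moduli spaces are. In dimension 2+1, Mess [Me] showed that the AdS moduli space over a hyperbolic surface is a product of two Teichmüller spaces. In dimension 3+1, Scannell [Sc] proved that the slices of flat spacetimes are exactly the manifolds modelled on $\mathbb H^3$, $\mathbb E^3$ or $\mathbb H^2\times\mathbb R$. For AdS, the expected answers were formulated as follows.

**Question 1** (Barbot [Ba, after Theorem 1.5]; compare [Q, Question 5.2]). If $M$ is hyperbolic, is every holonomy a deformation of a Fuchsian one, $\pi_1M\subset SO_0(3,1)\subset G$?

**Question 2** ([Q, Question 5.1]). Is every AdS slice modelled on $\mathbb H^3$ or $\mathbb H^2\times\mathbb R$?

**Previous results.** Both questions were posed in all dimensions.

- For hyperbolic $M$, the holonomies are Anosov ("quasi-Fuchsian") and form a union of components of the representation variety [BM, Ba]. Beyrer and Kassel [BK] extended this to all signatures.
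- Lee and Marquis [LM] found disconnected moduli spaces in dimensions 4+1 and 6+1, for Coxeter groups that are not lattices. They record Question 1 as open.
- The analogue of Question 2 fails in dimensions 4+1 to 8+1 by [LM], and in all dimensions at least 4+1 by Monclair, Schlenker and Tholozan [MST]. Those examples have Gromov hyperbolic groups, so by geometrization they have no counterpart in dimension 3+1.

We answer both questions negatively in dimension 3+1.

**Theorem A.** *For every $n$ there is a closed orientable hyperbolic 3-manifold $M$ such that $\mathcal A(M)$ has at least $n$ connected components. More precisely, $M$ has $n$ holonomies with pairwise distinct Chern–Simons invariants.*

These holonomies lie in distinct components even of $\mathrm{Hom}(\pi_1M,SL_d(\mathbb C))$, for every $d\ge5$. By Mostow rigidity, at most one of them deforms to a Fuchsian representation.

For the second theorem, recall the geometric decomposition [AFW]. An irreducible non-geometric $M$ is cut by a minimal family of tori and one-sided Klein bottles into hyperbolic pieces and Seifert pieces with hyperbolic base. It is a *graph manifold* if all pieces are Seifert. The *charge* of a Seifert piece with only Seifert neighbours is the Euler number of its Dehn filling along the fibres of those neighbours.

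**Theorem B.**

*(a) An AdS slice is either modelled on $\mathbb H^3$ or $\mathbb H^2\times\mathbb R$, or is irreducible and non-geometric and satisfies the following two conditions.*

- *(i) The Seifert pieces can be coloured black and white so that, whenever both sides of a decomposing surface lie in Seifert pieces, the two sides have different colours.*
- *(ii) Every Seifert piece with only Seifert neighbours has charge zero.*

*(b) Conversely, every manifold modelled on $\mathbb H^3$ or $\mathbb H^2\times\mathbb R$, and every graph manifold satisfying (i) and (ii), is an AdS slice.*

*(c) There are non-geometric AdS slices with only hyperbolic pieces, and others with pieces of both types.*

For example, let $\Sigma$ be a one-holed torus. Glue two copies of $\Sigma\times S^1$ by exchanging the two circle factors of the boundary. The result is a non-geometric AdS slice.

Theorem B does not give a complete criterion for non-geometric manifolds that have a hyperbolic piece. For those it gives necessary conditions and examples.

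**Method and credits.** For Theorem A, we turn polygons in the de Sitter plane into spacelike structures on a cusped hyperbolic manifold. Poincaré duality determines which Dehn fillings can be reached by deforming a given structure. We then find many polygons that lead to the same filling.

De Sitter polygons were used to build AdS spacetimes in [MST]. Duality has been used to study Dehn fillings in $SO(4,1)$ by Kapovich, Scannell and Francaviglia–Porti; see [FP]. The idea that Dehn filling can produce exotic structures appears in work announced by Ballas, Danciger, Lee and Marquis on convex projective structures [BDLM]. Our Chern–Simons computation follows Kirk and Klassen [KK]. Condition (ii) also appears in Hagen and Przytycki's work on cubulating graph manifolds [HP].

**Smoothing.** We use the following standard fact. Suppose an equivariant map is locally a homeomorphism onto the graph, in a timelike direction, of a piecewise smooth function whose pieces are spacelike up to their boundaries. Then it can be smoothed to a spacelike immersion, changing it only near the singular set. Indeed, thicken the quotient to an AdS manifold and choose a timelike vector field. In its flow boxes the hypersurface is a Lipschitz graph. Spacelike slopes form an open convex set, so one can mollify and patch.

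## 2. Equilateral polygons in the de Sitter plane

Let $E=\mathbb R^{2,1}$ have orthonormal basis $e,u,w$, with $w$ timelike. Call $\mathrm{span}(e,u)$ *horizontal*. Define $R,B\in\mathfrak{so}(E)$ by
$$Re=u,\quad Ru=-e,\quad Rw=0,\qquad Be=0,\quad Bu=w,\quad Bw=u.$$
For $0<\lambda<\pi/2$ and $\theta\in\mathbb R^k$, put
$$g_0=1,\quad g_i=g_{i-1}\exp(\lambda R)\exp(\theta_iB),\quad e_i=g_ie,\quad \nu=\sum_{i=1}^k g_iw.$$
If $g_k=1$, the $e_i$ are the vertices of a closed spacelike polygon in $\{\langle x,x\rangle=1\}\subset E$, with side length $\lambda$ and angles $\theta_i$. Let $\mathcal P$ be the set of such $P=(\lambda,\theta)$ that wind once around the $w$-axis.

Under $\mathfrak{so}(E)\cong E$, the linearization of $g_k=1$ is
$$\dot\lambda\,\nu\pm\sum_i\dot\theta_ie_i=0.$$
The vector $\nu$ is timelike, and two adjacent vertices span a spacelike plane. So these three vectors span $E$. Hence $\mathcal P$ is a manifold of dimension $k-2$, the map $\theta:\mathcal P\to\mathbb R^k$ is an immersion, and
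$$d\theta(T_P\mathcal P)^\perp=\{(\langle\xi,e_i\rangle)_i:\ \xi\in E,\ \xi\perp\nu\}.\tag{1}$$
The conormal bundle $\mathcal N=\{(P,\xi):\xi\perp\nu\}$ has dimension $k$. Where all $\theta_i\neq0$, define
$$\Psi(P,\xi)=\big(\langle\xi,e_i\rangle/\theta_i\big)_i\in\mathbb R^k.$$

**Proposition 2.1.** *For every $n$ there are an even $k\ge6$ and points $(P_a,\xi_a)\in\mathcal N$, $1\le a\le n$, with all angles nonzero, such that:*

- *$\Psi$ takes the same value at all these points and is a local diffeomorphism at each;*
- *the vectors $(\theta_i(P_a)^2)_i$ are pairwise distinct.*

*Proof.* Given $K\in\mathbb R^k$ and $(\xi,\lambda)$, define the $g_i$ recursively using $\theta_i=K_i\langle\xi,e_i\rangle$. This is possible because $e_i$ does not depend on $\theta_i$. We seek one $K$ for which the system
$$g_k=1,\qquad\langle\xi,\nu\rangle=0\tag{2}$$
of four equations in the four unknowns $(\xi,\lambda)$ has $n$ nondegenerate solutions.

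*Step 1: a function with many critical points.* For horizontal $\xi$ with polar coordinates $(r,\alpha)$, put $x_\varphi=r\cos(\alpha-\varphi)$ and $y_\varphi=r\sin(\alpha-\varphi)$. Let $\mathcal F$ be the closed linear span, in $C^2_{\rm loc}$, of the functions $y_\varphi\sinh(bx_\varphi)$ with $b,\varphi\in\mathbb R$.

Differentiating at $b=0$ gives $y_\varphi x_\varphi^{2j-1}\in\mathcal F$ for $j\ge1$. Moreover,
$$\int_0^{2\pi}y_\varphi x_\varphi^{2j-1}\cos2\varphi\,d\varphi=\Big(2\int_0^{2\pi}\sin^2\beta\cos^{2j}\beta\,d\beta\Big)r^{2j}\sin2\alpha.$$
So $\mathcal F$ contains $\chi(r^2)\sin2\alpha$, where $\chi(t)=t(t-1)\cdots(t-n)$. This function has $n$ nondegenerate critical points on the open ray $\alpha=\pi/4$.

Approximate it by a rational combination of the spanning functions. Clear denominators, allow repeated terms, and absorb signs into $b$. We obtain
$$\Phi=\sum_{j=1}^{J}y_{\varphi_j}\sinh(b_jx_{\varphi_j})$$
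with $n$ nondegenerate critical points at which $x_{\pi/4}$ takes distinct positive values. Adding two cancelling terms, we may assume $(b_1,\varphi_1)=(1,\pi/4)$.

*Step 2: solutions of (2).* Take $\varphi_j\in[0,2\pi)$. For large even $k$, choose disjoint pairs of indices $\{i_j,i_j+1\}$, in an order independent of $k$, with $2\pi i_j/k\to\varphi_j$. Set $K_{i_j}=b_j$, $K_{i_j+1}=-b_j$, and all other $K_i=0$.

Fix $j$ and write $b=b_j$. Let $x,y,z$ be the products of $\xi$ with the images of $e,u,w$ under $g_{i_j-1}\exp(\lambda R)$. The two angles of this pair are
$$\theta=bx,\qquad\theta'=-\theta-\lambda b(y\cosh\theta+z\sinh\theta)+O(\lambda^2).$$
So the factor $\exp(\theta B)\exp(\lambda R)\exp(\theta'B)$ of $g_k$ equals
$$1+\lambda\big(\cosh\theta\,R+\sinh\theta\,[B,R]-b(y\cosh\theta+z\sinh\theta)B\big)+O(\lambda^2).$$
We have $[B,R]w=e$. Thus, when $z=0$, this factor moves $w$ to first order by
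$$\lambda\big(\sinh(bx)\,e-by\cosh(bx)\,u\big)=-\lambda R\,\nabla(y\sinh bx).$$

Put $\lambda=\Lambda/k$ and consider
$$\Theta_k(\xi,\Lambda)=\big(\lambda^{-1}(g_kw)_{\rm hor},\ \langle g_ke,u\rangle,\ k^{-1}\langle\xi,\nu\rangle\big).$$
The element $g_k$ is a product of $J$ factors as above and $J+1$ rotations about $w$. Hence $\Theta_k$ is a fixed smooth function of $\xi$, $\Lambda$, $1/k$ and the $i_j/k$. It therefore converges in $C^1_{\rm loc}$ to a map
$$\big(\Theta'(\xi,\Lambda),\ \sin\Lambda,\ \langle\xi,w\rangle\big),$$
where $\Theta'(\xi,2\pi)=-R\nabla\Phi(\xi)$ for horizontal $\xi$.

Each of our critical points, with $\Lambda=2\pi$, is a nondegenerate zero of this limit. Near these zeros $g_k$ is close to $1$, so $\Theta_k=0$ is equivalent to (2). For large $k$ we get $n$ nondegenerate solutions of (2). Their polygons are close to the equator traversed once, and their values of $\theta_{i_1}^2$ are distinct. Fix such a $k$.

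*Step 3: making all angles nonzero.* The solutions $(P_a,\xi_a)$ depend smoothly on $K$ in a small open set. Pass to a nonempty open subset on which all $K_i\ne0$, and on which each function $\langle\xi_a,e_i\rangle$ vanishes either identically or nowhere.

Fix $a$, and let $I$ be the set of $i$ for which this function vanishes. The map $K\mapsto(P_a,\xi_a)$ has rank at least $k-|I|$, because $K_i=\theta_i/\langle\xi_a,e_i\rangle$ for $i\notin I$.

Suppose $i_0\in I$. Since $\xi_a$ is close to a nonzero horizontal vector, some two adjacent indices lie outside $I$. So the polygons with $\theta_i=0$ for all $i\in I$ form a manifold of dimension $k-2-|I|$. Over each of them, the conditions $\xi\perp\nu$ and $\xi\perp e_{i_0}$ define a line. The rank is then at most $k-1-|I|$, a contradiction.

Thus $I=\emptyset$ and all angles are nonzero. The identity $\Psi(P_a,\xi_a)=(1/K_i)_i$ holds on an open set of $K$, which proves the proposition. ∎

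## 3. From polygons to cusped manifolds

Let $k\ge6$ be even, and let $\Pi\subset\mathbb H^3$ be the ideal right-angled antiprism with $k$ vertices [Th, §6.8]. It has triangular faces $f_i$, $i\in\mathbb Z/k$, and two further faces $t_0,t_1$, indexed modulo 2. The face $f_i$ shares edges with $f_{i-1}$, $f_{i+1}$ and $t_{i+1}$. At the $i$-th ideal vertex, the pairs of opposite faces are $(f_i,t_i)$ and $(f_{i-1},f_{i+1})$. There are $k+2$ faces and $2k$ edges.

Let $W$ be the reflection group of $\Pi$, with generators named after the faces. Let $W^+$ be its orientation-preserving subgroup. Let $\Gamma\subset W^+$ be the kernel of the map $W\to(\mathbb Z/2)^2$ that sends faces of even and odd index to the two basis vectors.

Adjacent faces have opposite parity, so $\Gamma$ is torsion-free. The compact core $N$ of $\mathbb H^3/\Gamma$ has $k$ boundary tori $T_i$. The group $\pi_1T_i$ has basis
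$$m_i=f_it_i,\qquad l_i=(f_{i-1}f_{i+1})^{\pm1},$$
where the sign is chosen to make the basis positively oriented.

Write $V=\mathbb R^{1,1}\oplus E$, with the first coordinate of $\mathbb R^{1,1}$ timelike. Given $P\in\mathcal P$, define vectors of $\mathbb R^{1,1}$, indexed modulo 2, by
$$c_0=(1,0),\quad c_1=(\sec\lambda,\tan\lambda),\quad\mathbf t_0=(\tan\lambda,\sec\lambda),\quad\mathbf t_1=(0,-1).$$
Put $\mathbf f_i=(e_i+\cos\lambda\;c_i)/\sin\lambda$. The $\mathbf f_i$ and $\mathbf t_i$ are unit spacelike vectors, and
$$\langle\mathbf f_i,\mathbf f_{i+1}\rangle=\langle\mathbf f_i,\mathbf t_{i+1}\rangle=0,\qquad\langle\mathbf f_i,\mathbf t_i\rangle=-1.\tag{3}$$
The reflections in these vectors define $\rho_P:W\to O(3,2)$, with $\rho_P(W^+)\subset G$.

Conversely, every nearby system of unit vectors satisfying (3) comes from a polygon, up to $G$. Indeed, define $\lambda$ by $\langle\mathbf t_0,\mathbf t_1\rangle=-\sec\lambda$. Then (3) fixes the projection of $\mathbf f_i$ to $\mathrm{span}(\mathbf t_0,\mathbf t_1)$. The remaining equations become $\langle e_i,e_i\rangle=1$ and $\langle e_i,e_{i+1}\rangle=\cos\lambda$. This is a smooth change of variables, so the converse also holds for first-order deformations.

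From now on, assume all $\theta_i\ne0$. One computes $\langle\mathbf f_{i-1},\mathbf f_{i+1}\rangle=-\cosh\theta_i$. Hence $\rho_P(l_i)$ is a boost of length $2|\theta_i|$ on the Lorentzian plane $F_i=\mathrm{span}(\mathbf f_{i-1},\mathbf f_{i+1})$, and is trivial on $F_i^\perp$. The element $\rho_P(m_i)$ is trivial on $F_i$ and is a nontrivial parabolic on $F_i^\perp\cong\mathbb R^{2,1}$.

For $\rho:\Gamma\to G$ near $\rho_P$, let $X_i,Y_i$ be the principal logarithms of $\rho(m_i),\rho(l_i)$. They commute.

**Lemma 3.1.** *Every $\rho$ sufficiently near $\rho_P$ admits an equivariant spacelike immersion of $\widetilde N$ with two properties. On a collar of $T_i$ it has the form*
$$(\alpha,\beta,r)\mapsto\exp(\alpha X_i+\beta Y_i)\,\gamma_i(r).$$
*The induced metrics on the tori $r=\mathrm{const}$ have negative definite derivative in the outward direction.*

*Proof.* First take $\rho=\rho_P$. Let $S$ be the set of points $\cosh r\;c+\sinh r\;e'$, where $r\ge0$, the point $c$ lies on the hyperbola branch through $c_0,c_1$, and $e'$ lies on the polygon. Since the polygon winds once, $S$ is locally a graph, including along the axis $r=0$.

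Over the edge $[e_i,e_{i+1}]$, the set $S$ is a wedge of angle $\lambda$ in a totally geodesic $\mathbb H^3$. The linear span of this wedge contains $\mathbf t_0,\mathbf t_1,\mathbf f_i,\mathbf f_{i+1}$. Let $Q_i$ be the part of the wedge where the products with these four vectors are nonpositive.

In the upper half-space model, the wedge is $0\le\arg z\le\lambda$. The two $t$-faces are hemispheres centred at $0$, of radii $1$ and $\sec\lambda+\tan\lambda$. Each $f$-face is a hemisphere centred on one wall and tangent to the other, orthogonal to one $t$-face and tangent to the other. So $Q_i$ is a finite-volume polyhedron with two ideal vertices, whose combinatorial type does not depend on $\lambda$. When $\lambda=2\pi/k$ and $\theta=0$, the $Q_i$ make up $\Pi$.

We thus have a face-preserving homeomorphism $\Pi\to\bigcup Q_i$. Extend it $\rho_P$-equivariantly to $\mathbb H^3$. The reflections $t_0,t_1$ preserve $S$. The reflection $f_i$ preserves $S$ near its own face, because $\mathbf f_i$ lies in the span of the only wall which that face meets. So the extended map is locally a homeomorphism onto a translate of $S$.

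Next we straighten the $i$-th end. Use Poincaré coordinates centred at the null vector $\mathbf f_i+\mathbf t_i$. The metric is
$$h^{-2}(dh^2+d\alpha^2+g_{1,1})\quad\text{on }(0,\infty)\times\mathbb R\times\mathbb R^{1,1}.$$
Here $m_i$ translates $\alpha$, and $l_i$ is a linear boost of $\mathbb R^{1,1}$. The pieces of the end lie in hyperplanes containing $\mathbf f_i$ and $\mathbf t_i$. So the end develops onto $[h_0,\infty)\times\mathbb R\times\sigma$, where $\sigma$ is an $l_i$-invariant spacelike broken line.

For $x\in\sigma$, the vector $l_ix-x$ is spacelike, which forces $x$ to be timelike. In polar coordinates on the timelike quadrant, $g_{1,1}=e^{2\psi}(d\beta^2-d\psi^2)$. The line $\sigma$ is a graph $\psi=\psi_0(\beta)$, with $\psi_0$ periodic and $\sup|\psi_0'|<1$.

Replace $\psi_0$ by $\chi(h)\psi_0$, where $\chi$ decreases from 1 to 0. The hypersurface stays spacelike provided
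$$(\chi\psi_0')^2+e^{2\chi\psi_0}(\chi'\psi_0)^2<1,$$
which holds if $|\chi'|$ is small. For large $h$ the end now has the required form, and the metric on the tori is $h^{-2}$ times a fixed metric. Smooth the remaining singular set, which is compact modulo $\Gamma$, and truncate.

For nearby $\rho$, regard equivariant maps to $V$ as sections of the flat bundle. A partition of unity gives sections that depend continuously on $\rho$ in the $C^1$ topology and have the stated form on smaller collars. Normalize them to lie in AdS. Being spacelike and having contracting tori are open conditions. ∎

## 4. Breaking the reflection symmetry

For $\rho$ near $\rho_P$, the two simple extreme eigenvalues of $\rho(l_i)$ still define a Lorentzian plane $F_i$. Let $H_i$ be its unit boost generator, with sign chosen so that $Y_i=2\theta_iH_i$ at $\rho_P$. The centralizer of a nonzero element of $\mathfrak{so}(2,1)$ is its span. Hence
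$$X_i=x_iH_i+Z_i,\qquad Y_i=y_iH_i+\kappa_iZ_i,\qquad 0\ne Z_i\in\mathfrak{so}(F_i^\perp).$$
Put $\eta_i=-\frac12\operatorname{tr}Z_i^2$. At $\rho_P$ we have $(x,y,\eta,\kappa)=(0,2\theta,0,0)$. Direct computation gives
$$\operatorname{tr}(X_i\,dY_i-Y_i\,dX_i)=2(x_i\,dy_i-y_i\,dx_i)-2\eta_i\,d\kappa_i.\tag{4}$$
Varying the pair by conjugation contributes nothing here, since $[X_i,Y_i]=0$.

**Proposition 4.1.** *There is a $2k$-dimensional ball $\mathcal D\subset\mathrm{Hom}(W^+,G)$ through $\rho_P$ on which $\eta:\mathcal D\to\mathbb R^k$ is a submersion. Near $\rho_P$, the submanifold $\mathcal D_0=\{\eta=0\}$ has a parametrization $\rho(P',\xi)$ by a neighbourhood of $(P,0)$ in $\mathcal N$, such that $\rho(P',0)=\rho_{P'}$ and*
$$x_i=2\langle\xi,e_i(P')\rangle+O(|\xi|^2),\qquad y_i=2\theta_i(P')+O(|\xi|).\tag{5}$$

*Proof.* All cohomology has coefficients in $\mathfrak g$, twisted by $\mathrm{Ad}\rho_P$. The group $W/\Gamma$ acts on the cohomology of $N$ and of each $T_i$. Subscripts $+$ and $-$ denote the parts on which it acts by the trivial character and the orientation character. By transfer,
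$$H^*(W)=H^*_+(N),\qquad H^*(W^+)=H^*_+(N)\oplus H^*_-(N).$$

*The boundary.* We have $H^0(T_i)=\mathrm{span}(H_i,Z_i)$, so $\dim H^1(T_i)=4$. The element $f_if_{i+1}\in W^+$ acts on $H^0(T_i)$ by $-1$. Therefore $H^0_\pm(\partial N)=0$ and $H^0_\pm(N)=0$.

Varying $x_i,y_i,\eta_i,\kappa_i$ gives four classes in $H^1(T_i)$. On their span the cup product is
$$\operatorname{tr}(dX_i\wedge dY_i)=2\,dx_i\wedge dy_i-d\eta_i\wedge d\kappa_i.\tag{6}$$
This form is nondegenerate, so the four classes are a basis. Both $f_i$ and $f_{i+1}$ act on these parameters by $(x_i,y_i,\eta_i,\kappa_i)\mapsto(-x_i,y_i,\eta_i,-\kappa_i)$. Thus $(dy,d\eta)$ are coordinates on $H^1_+(\partial N)$, and $(dx,d\kappa)$ are coordinates on $H^1_-(\partial N)$.

*Dimensions.* The Davis complex of $W$ is a contractible square complex with finite stabilizers. It has one orbit of vertices, $k+2$ orbits of edges and $2k$ orbits of squares. With coefficients in $\mathfrak g$, these orbits contribute equivariant cochain spaces of dimensions $10,4,1$ respectively. After twisting by the orientation character, the dimensions are $10,6,3$. Taking Euler characteristics gives
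$$\dim H^1_+(N)-\dim H^2_+(N)=2k-2,\qquad\dim H^1_-(N)-\dim H^2_-(N)=2.\tag{7}$$

Classes in $H^1_+(N)$ are first-order deformations of the unit vectors $\mathbf f_i,\mathbf t_j$ that preserve the orthogonality relations, taken modulo $\mathfrak g$. Since $\operatorname{tr}\rho(m_i)=1+4\langle\mathbf f_i,\mathbf t_i\rangle^2$, the differential $d\eta_i$ is a nonzero multiple of $d\langle\mathbf f_i,\mathbf t_i\rangle$. By the converse stated after (3),
$$H^1_+(N)\cap\ker d\eta=T_P\mathcal P.$$
This space has dimension $k-2$, and $dy=2\,d\theta$ is injective on it. Comparing with (7), we find that $\dim H^1_+(N)=2k-2$ and that $d\eta$ maps $H^1_+(N)$ onto $\mathbb R^k$. Also, $H^1_+(N)$ injects into $H^1(\partial N)$.

It follows that $H^1_+(N,\partial N)=0$. Poincaré duality gives $H^2_-(N)=0$. By (7), $\dim H^1_-(N)=2$, so $\dim H^1(W^+)=2k$.

*Smoothness.* The group $W^+$ has a presentation with $k+1$ generators and one relation $(fg)^2=1$ for each pair of adjacent faces $f,g$. Near $\rho_P$, each relation confines $\rho(fg)$ to a conjugacy class of codimension 4. The linearized equations have a solution space of dimension
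$$10+2k=10(k+1)-4\cdot2k.$$
So the equations are transverse, and $\mathrm{Hom}(W^+,G)$ is smooth at $\rho_P$.

Let $\mathcal D$ be a small slice to the conjugation orbits that contains the nearby $\rho_{P'}$. Then $T\mathcal D=H^1(W^+)$, the map $\eta$ is a submersion, and $T\mathcal D_0=T\mathcal P\oplus H^1_-(N)$.

*The normal direction.* By Poincaré duality, the image of $H^1(N)$ in $H^1(\partial N)$ is Lagrangian. It splits as $L_+\oplus L_-$, so $L_-$ is the annihilator of $L_+$. By (6), a vector $(x',\kappa')$ lies in $L_-$ exactly when
$$\sum_i(2x_i'\dot y_i+\kappa_i'\dot\eta_i)=0\quad\text{for all }(\dot y,\dot\eta)\in L_+.$$
The map $d\eta:L_+\to\mathbb R^k$ is onto, with kernel $T\mathcal P$. So $(x',\kappa')\mapsto x'$ is an isomorphism from $L_-$ onto the two-dimensional space (1). Since $\dim H^1_-(N)=2$, we also have $H^1_-(N)\cong L_-$.

This argument applies at every nearby $P'$. Hence $\frac12dx$ identifies the normal bundle of $\mathcal P$ in $\mathcal D_0$ with $\mathcal N$. A tubular neighbourhood gives (5). ∎

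Shrink $\mathcal D$ so that Lemma 3.1 applies throughout it, with $y_i\neq0$ and $|x_i\kappa_i/y_i|<1$. Define
$$s_i=x_i/y_i,\qquad\delta_i=\eta_i(1-s_i\kappa_i)^2.$$

## 5. Dehn filling and the proof of Theorem A

For coprime pairs $(p_i,q_i)$ with $p_i>0$, let $N(p,q)$ be the Dehn filling of $N$ along the curves $m_i^{p_i}l_i^{q_i}$.

**Lemma 5.1.** *Suppose $\rho\in\mathcal D$ satisfies*
$$s_i=-q_i/p_i,\qquad\delta_i=(2\pi/p_i)^2\qquad\text{for all }i.\tag{8}$$
*Then $\rho|_\Gamma$ factors through a holonomy of an AdS slice $N(p,q)$.*

*Proof.* Drop the index $i$. Since $\eta>0$, we have $Z=\sqrt\eta\,J$, where $J$ is the unit rotation generator of a spacelike plane. Equations (8) say that $pX+qY=2\pi J$.

The elements $X,Y$ span the same plane as $H,J$. So the vector fields $H$ and $J$ are spacelike on the collar of Lemma 3.1. The collar therefore lies in the set of points
$$\cosh r\,(\cos\vartheta\;a(\alpha)+\sin\vartheta\;\varepsilon)+\sinh r\;b(\beta),\qquad r>0,\ |\vartheta|<\pi/2.$$
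Here $a$ parametrizes a branch of the unit timelike hyperbola in $F$, and $b$ parametrizes the unit circle rotated by $J$. The unit timelike vector $\varepsilon$ is orthogonal to both. The metric is
$$dr^2-\cosh^2r\,d\vartheta^2+\cosh^2r\cos^2\vartheta\,d\alpha^2+\sinh^2r\,d\beta^2.$$

The collar is a graph $\vartheta=\vartheta(r)$ with $|\vartheta'|\cosh r<1$. The length $\sinh r$ of $J$ decreases outward, so $r$ does too. Continue the graph to $r=0$, keeping it spacelike and making $\vartheta$ constant near $0$. Near $r=0$ the resulting hypersurface is a tube in a totally geodesic $\mathbb H^3$, so it is smooth.

The group $\pi_1T$ acts on the $(\alpha,\beta)$-plane as a lattice of translations, in which $m^pl^q$ is the primitive vector $(0,2\pi)$. We have therefore attached a solid torus with this meridian. ∎

For a connection form $A$, put $CS(A)=\operatorname{tr}(A\,dA+\frac23A^3)$. A representation $\rho:\pi_1M\to SL_5(\mathbb C)$ with flat connection form $A$ has Chern–Simons invariant
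$$\mathrm{cs}(\rho)=\int_MCS(A)\in\mathbb C/8\pi^2\mathbb Z.$$
This invariant is locally constant in $\rho$. It is unchanged by conjugation and by the inclusions $SL_5\subset SL_d$.

**Lemma 5.2.** *There is a smooth function $I:\mathcal D\to\mathbb C$ with*
$$dI|_{\mathcal D_0}=\pm2\sum_iy_i^2\,ds_i$$
*such that, whenever (8) holds, the invariant on $N(p,q)$ satisfies*
$$\mathrm{cs}(\rho)=I(\rho)+C(p,q)+O(\max_i1/p_i).$$
*The sign is universal, and $C(p,q)$ depends on neither $P$ nor $\rho$.*

*Proof.* Since $SL_5(\mathbb C)$ is 2-connected, trivializations of bundles over a 3-manifold extend from any subcomplex. So we can choose flat connection forms $A_\rho$ on $N$, depending smoothly on $\rho\in\mathcal D$, that equal $X_i\,d\alpha+Y_i\,d\beta$ near $T_i=\mathbb R^2/\mathbb Z^2$. Put $I(\rho)=\int_NCS(A_\rho)$.

For a family of flat connections, Stokes' theorem gives
$$\frac d{dt}\int CS(A)=\pm\int_\partial\operatorname{tr}(A\wedge\dot A).\tag{9}$$
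Together with (4), this gives the formula for $dI$.

Consider one filling torus and drop its index. Choose $p',q'$ with $pq'-qp'=1$, and put
$$U=pX+qY=2\pi J,\qquad U'=p'X+q'Y=(p'U+Y)/p.$$
Let $c(U,U')$ be the integral of $CS$ over the solid torus, for a flat connection with these constant components near the boundary. Two such connections differ by a gauge transformation that is trivial near the boundary. So $c$ is well defined modulo $8\pi^2$, and it is invariant under conjugation.

Applying (9) to the path $(U,tU')$ gives $c(U,U')=c(U,0)\pm\operatorname{tr}(UU')$. The first term is a universal constant, because all the elements $2\pi J$ are conjugate. For the second,
$$\operatorname{tr}(UU')=-8\pi^2p'/p-4\pi\kappa\sqrt\eta/p.$$
Summing over the filling tori proves the lemma. ∎

**Proof of Theorem A.** Take $k$ and $(P_a,\xi_a)$ from Proposition 2.1, and let $\zeta$ be the common value of $\Psi$. All the $P_a$ give representations of the same group. Let $\mathcal D^a$ and $I_a$ be the corresponding balls and functions.

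By (5), as $\tau\to0$,
$$\tau^{-1}s\big(\rho(P',\tau\xi')\big)\longrightarrow\Psi(P',\xi')$$
in $C^1$ near $(P_a,\xi_a)$. So for one small $\tau>0$ there are points $\rho_a\in\mathcal D^a_0$ with $s(\rho_a)=\tau\zeta$, at which $s|_{\mathcal D_0^a}$ is a local diffeomorphism. The vectors $(y_i(\rho_a)^2)_i$ are close to $(4\theta_i(P_a)^2)_i$, so they are pairwise distinct.

At $\rho_a$ we have $d\delta_i=(1-s_i\kappa_i)^2d\eta_i$. Hence $(s,\delta):\mathcal D^a\to\mathbb R^{2k}$ is a local diffeomorphism there. Let $\rho_a(s,\delta)$ be its local inverse. All these inverses are defined on a common neighbourhood of $(\tau\zeta,0)$.

For $a\ne b$, Lemma 5.2 shows that
$$\Delta_{ab}(s)=I_a(\rho_a(s,0))-I_b(\rho_b(s,0))$$
has nonzero differential at $\tau\zeta$. We can therefore choose $s^*$ near $\tau\zeta$ with $\Delta_{ab}(s^*)\notin8\pi^2\mathbb Z$ for all $a\ne b$.

Choose a sequence of coprime pairs with every $p_i\to\infty$ and $-q_i/p_i\to s_i^*$. Define $(s,\delta)$ by (8), so that $(s,\delta)\to(s^*,0)$. Far along the sequence, three things hold.

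- The manifold $M=N(p,q)$ is hyperbolic, by Thurston's Dehn filling theorem [Th].
- Each $\rho_a(s,\delta)$ is an AdS holonomy of $M$, by Lemma 5.1.
- The $n$ Chern–Simons invariants are distinct, because by Lemma 5.2 their differences converge to $\Delta_{ab}(s^*)\ne0$ in $\mathbb C/8\pi^2\mathbb Z$. ∎

## 6. Obstructions: proof of Theorem B(a)

Let $M$ be an AdS slice with holonomy $\rho$. Let $d$ be the induced distance on $\widetilde M$. The first lemma is standard.

**Lemma 6.1.** *The immersion embeds $\widetilde M$ as a hypersurface $S\cong\mathbb R^3$, and*
$$-\langle x,y\rangle\ge\cosh d(x,y)\qquad\text{for all }x,y\in S.\tag{10}$$

*Proof.* A negative definite plane $\Omega\subset V$ presents AdS as $\mathbb H^3\times S^1$ with metric $g_{\mathbb H^3}-\cosh^2r\,dt^2$. Here $\sinh r$ is the length of the projection to $\Omega^\perp$. The map $\widetilde M\to\mathbb H^3$ does not decrease lengths, and $\widetilde M$ is complete. So this map is a diffeomorphism with 1-Lipschitz inverse.

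Let $y\ne x$, and let $y'$ be the projection of $y$ to $x^\perp$. Take $\Omega=\mathrm{span}(x,w)$, with $w\perp x$ a unit timelike vector. Then
$$0<\sinh^2d(x,y)\le\langle y',y'\rangle+\langle y',w\rangle^2$$
for every such $w$. So $y'$ is neither zero nor timelike, and the infimum of the right side is $\langle y',y'\rangle=\langle x,y\rangle^2-1$. The sign in (10) follows from connectedness of $S$. ∎

Thus $M$ is irreducible and aspherical, and $\rho$ is discrete and faithful. We identify $\pi_1M$ with its image.

**Lemma 6.2.** *An undistorted free abelian subgroup $A\subset\pi_1M$ has rank at most 2. If it has rank 2, it is diagonalizable over $\mathbb R$. The logarithms of the absolute values of its eigenvalues are then $\pm\omega_1,\pm\omega_2,0$, where $\omega_1,\omega_2$ are independent linear forms on $A\otimes\mathbb R$.*

*Proof.* Decompose $V$ into generalized eigenspaces, grouped by the logarithm $\omega$ of the absolute value. The spaces for $\omega$ and $\omega'$ are orthogonal unless $\omega+\omega'=0$. Isotropic subspaces have dimension at most 2, so the forms are $\pm\omega_1,\pm\omega_2,0$, counted with multiplicity.

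Applying (10) to powers of $a\in A$ gives $\max_j|\omega_j(a)|\ge c\|a\|$ for some $c>0$. So $(\omega_1,\omega_2)$ is injective on $A\otimes\mathbb R$. In rank 2 the five forms are distinct, so the five spaces are lines. ∎

This excludes $\mathbb E^3$.

**Nil and Sol.** Let $\exp Z\in\pi_1M$ be a nontrivial unipotent element. We claim that $Z^3\ne0$.

Otherwise $Z^2=\pm\langle\cdot,v\rangle v$, with $v$ null or zero. Put $f(x)=\langle x,v\rangle$ on $S$. Then $\langle x,(\exp Z)x\rangle=-1\pm f(x)^2/2$. By (10) and compactness of $M$, the function $|f|$ is bounded away from zero. Decomposing $v$ along $x$, $T_xS$ and the timelike normal gives $|\nabla f|\ge|f|$. So $\log|f|$ is bounded below and has gradient of length at least 1 on a complete manifold, which is impossible.

In $\mathfrak g$, nilpotent Jordan blocks of even size occur in pairs. So $Z$ is a single block of size 5. Its centralizer in $\mathrm{End}(V)$ is abelian, and its centralizer in $\mathfrak g$ is $\mathrm{span}(Z,Z^3)$.

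If $M$ is modelled on Nil or Sol, the Lie–Kolchin theorem lets us pass to a torus bundle cover whose group has unipotent commutator subgroup. For Nil we get a nontrivial central unipotent element. The group is then abelian, a contradiction.

For Sol, the commutator subgroup is $\mathbb Z^2$, and its logarithm is a lattice in some $\mathrm{span}(Z,Z^3)$. The monodromy acts by $Z\mapsto\mu Z+\mu'Z^3$, hence by $Z^3\mapsto\mu^3Z^3$. It preserves the lattice, so $|\mu|=1$. This contradicts the fact that it is Anosov.

**Seifert pieces.** We use two known facts about distortion.

- In a non-geometric irreducible $M$, the groups of the decomposing surfaces are undistorted. Indeed, $\widetilde M$ is bilipschitz to the universal cover of a nonpositively curved closed manifold, by a map preserving the decomposition [KL].
- In a manifold modelled on $\widetilde{SL_2\mathbb R}$, the vertical torus over a closed geodesic has undistorted group. Projection to the base and the translation-number quasimorphism give the lower bound on word length.

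Let $P$ be a Seifert piece, or $M$ itself in the $\widetilde{SL_2\mathbb R}$ case. Let $h$ be the square of its regular fibre. By Lemma 6.2, $h$ is diagonalizable with positive eigenvalues.

**Lemma 6.3.** *The element $h$ is a nontrivial boost of a Lorentzian plane $F_P$, and is trivial on $F_P^\perp$.*

*Proof.* The centralizer $C$ of $h$ in $\pi_1P$ contains a nonabelian free group. So $h$ cannot have five distinct eigenvalues. It remains to exclude eigenvalues $\mu,\mu,1,\mu^{-1},\mu^{-1}$ with $\mu>1$.

In that case let $V^\pm$ be the two-dimensional eigenspaces, and let $x^\pm$ be the components of a point $x\in S$. By (10), $\langle x,h^jx\rangle$ is unbounded, so $x^\pm\ne0$. For $\gamma\in C$, letting $j\to\infty$ in $\langle x,h^j\gamma x\rangle<0$ gives $\langle x^-,\gamma x^+\rangle\le0$.

So $C$ preserves a nonzero closed convex cone contained in a half-plane of $V^+$. The boundary of this cone consists of at most two rays. Hence $C$ is virtually triangular on $V^+$, and therefore on its dual $V^-$. This makes $C$ virtually solvable, a contradiction. ∎

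The group $\pi_1P$ preserves $F_P$, so it acts on the hyperbolic line of timelike directions in $F_P$. This gives a homomorphism
$$\tau_P:\pi_1P\to\mathrm{Isom}(\mathbb R)$$
under which the fibre is a nontrivial translation.

A closed orientable Seifert manifold admits such a homomorphism exactly when its Euler number vanishes. To see this, use the standard presentation, with relations $q_j^{\alpha_j}h_0^{\beta_j}=1$ for the fibre $h_0$. Elements that centralize $h_0$ must act by translations, and elements that invert it must act by reflections. The surface relation then reduces to $\sum\beta_j/\alpha_j=0$. In particular, $\widetilde{SL_2\mathbb R}$ is excluded.

By geometrization, it remains to prove (i) and (ii) for non-geometric $M$. Work with the lifts of the pieces to $\widetilde M$. The fibres of adjacent Seifert lifts $P,P'$ are independent in their common $\mathbb Z^2$. By Lemma 6.3, each fibre is killed by one of $\omega_1,\omega_2$. By independence, they are killed by different ones. Hence $F_P\perp F_{P'}$.

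For (i), let $\mathcal C$ be the closed convex cone spanned by $S$. By (10), any two of its vectors have nonpositive product. For $x\in S$, let $x_P$ be the orthogonal projection of $x$ to $F_P$. If $\mu>1$ is the top eigenvalue of $h$, then
$$x_P=\lim_{j\to\infty}\mu^{-j}(h^jx+h^{-j}x)\in\mathcal C.$$
The vector $x_P$ is timelike, because $\langle x,h^jx\rangle\to-\infty$.

The oriented negative definite planes in $V$ form two components, each preserved by $G$. For adjacent Seifert lifts, let $\epsilon(P,P')=\pm1$ record the component of the plane with basis $(x_P,x_{P'})$. This sign is independent of $x$, antisymmetric, and $\pi_1M$-invariant.

If $P''$ is another Seifert neighbour of $P$, then $x_{P'}$ and $x_{P''}$ are timelike vectors of $F_P^\perp\cong\mathbb R^{2,1}$ with nonpositive product. They lie in the same time cone, so $\epsilon(P,P')=\epsilon(P,P'')$. Colour $P$ by this common sign, and colour pieces without Seifert neighbours arbitrarily. This proves (i).

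Finally, $F_P\perp F_{P'}$ implies that $\tau_P$ kills the fibres of all Seifert neighbours. If $P$ has only Seifert neighbours, $\tau_P$ therefore descends to the filling that defines its charge. So that charge is zero, which proves (ii). ∎

## 7. Constructions: proof of Theorem B(b) and B(c)

**Geometric manifolds.** Hyperbolic manifolds are totally geodesic slices. For $\mathbb H^2\times\mathbb R$, consider the map $(x,y,\vartheta)\mapsto\cos\vartheta\;x+\sin\vartheta\;y$, with $x\in\mathbb H^2\subset\mathbb R^{2,1}$ and $y\in\mathbb H^1\subset\mathbb R^{1,1}$. It shows that if $P$ has an $\mathbb H^2\times\mathbb R$ metric $g_P+dt_P^2$, then
$$-d\vartheta^2+\cos^2\vartheta\;g_P+\sin^2\vartheta\;dt_P^2\tag{11}$$
is an AdS metric on $P\times(0,\pi/2)$. If the base has geodesic boundary, then (11) has totally geodesic timelike boundary.

**Graph manifolds.** Suppose (i) and (ii) hold. By (i), all decomposing surfaces are tori between pieces of opposite colours. By (ii), each piece has a homomorphism $\tau_P:\pi_1P\to\mathrm{Isom}(\mathbb R)$ that sends its own fibre to a nontrivial translation and kills the neighbouring fibres.

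On a torus $T$ between $P$ and $P'$, the pair $(\tau_{P'},\tau_P)$ embeds $\pi_1T$ as a lattice in $\mathbb R^2$. The boundary lengths of a hyperbolic 2-orbifold can be prescribed freely. Choose a hyperbolic metric $g_P$ with geodesic boundary on the base of $P$, so that the length of the circle under each $T$ generates the cyclic group $\tau_{P'}(\pi_1T)$.

Together with $\tau_P$, this defines an $\mathbb H^2\times\mathbb R$ metric on $P$. Its marked boundary torus $T$ is $\mathbb R^2/(\tau_{P'},\tau_P)(\pi_1T)$.

Use (11) on black pieces, and exchange sine and cosine on white pieces. On $T\times(0,\pi/2)$, both sides induce
$$-d\vartheta^2+\cos^2\vartheta\;dt_{\rm white}^2+\sin^2\vartheta\;dt_{\rm black}^2.$$
The boundaries are totally geodesic, so the pieces glue to a time-oriented AdS structure on $M\times(0,\pi/2)$. A level set of $\vartheta$ meets the gluing hypersurfaces orthogonally, so it is a $C^1$ spacelike hypersurface. Smoothing it proves (b).

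**Hyperbolic pieces.** Take $N$ and $\rho_P$ as in Section 3. We showed that $\dim H^1(W)=2k-2$. This means that the $2k$ orthogonality equations on the $k+2$ unit vectors are independent. Also, $\eta$ is a submersion on their solution set. So there are representations of $W$ near $\rho_P$ with all $\eta_i<0$. For these, $m_i$ and $l_i$ are boosts of orthogonal Lorentzian planes.

The collar of Lemma 3.1 then lies in a region with metric
$$dr^2+\cosh^2r\,(-d\vartheta^2+\cos^2\vartheta\,d\alpha^2+\sin^2\vartheta\,d\beta^2),\qquad0<\vartheta<\pi/2.$$
The squared lengths of $\partial_\alpha$ and $\partial_\beta$ add up to $\cosh^2r$, so $|r|$ decreases outward. As in Lemma 5.1, continue the collar to $r=0$, making $\vartheta$ a constant $\vartheta_i$ near $0$. Now $N$ meets each totally geodesic timelike hypersurface $r=0$ orthogonally.

Reflecting in these hypersurfaces shows that the double of $N$ is an AdS slice. It has two hyperbolic pieces.

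Alternatively, attach to each $T_i$ a copy of $\Sigma\times S^1$, where $\Sigma$ is a hyperbolic one-holed torus. Give $\partial\Sigma$ and $S^1$ the boost lengths of $m_i$ and $l_i$, and use the level $\vartheta=\vartheta_i$ of (11). The gluing is again $C^1$. After smoothing, we get an AdS slice with one hyperbolic piece and $k$ Seifert pieces. This proves (c). ∎

## References

[AFW] M. Aschenbrenner, S. Friedl, H. Wilton, *3-Manifold Groups*, EMS, 2015.

[BDLM] S. Ballas, J. Danciger, G.-S. Lee, L. Marquis, *Exotic real projective Dehn surgery space*, lecture slides by J. Danciger, Strasbourg, 2022.

[Ba] T. Barbot, *Deformations of Fuchsian AdS representations are quasi-Fuchsian*, J. Differential Geom. 101 (2015), 1–46.

[BM] T. Barbot, Q. Mérigot, *Anosov AdS representations are quasi-Fuchsian*, Groups Geom. Dyn. 6 (2012), 441–483.

[BK] J. Beyrer, F. Kassel, *$\mathbb H^{p,q}$-convex cocompactness and higher higher Teichmüller spaces*, Geom. Funct. Anal. 35 (2025), 1223–1312.

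[FP] S. Francaviglia, J. Porti, *Rigidity of representations in SO(4,1) for Dehn fillings on 2-bridge knots*, Pacific J. Math. 238 (2008).

[HP] M. Hagen, P. Przytycki, *Cocompactly cubulated graph manifolds*, Israel J. Math. 207 (2015).

[KL] M. Kapovich, B. Leeb, *3-manifold groups and nonpositive curvature*, Geom. Funct. Anal. 8 (1998).

[KK] P. Kirk, E. Klassen, *Chern–Simons invariants of 3-manifolds decomposed along tori and the circle bundle over the representation space of $T^2$*, Comm. Math. Phys. 153 (1993).

[LM] G.-S. Lee, L. Marquis, *Anti-de Sitter strictly GHC-regular groups which are not lattices*, arXiv:1708.02101.

[Me] G. Mess, *Lorentz spacetimes of constant curvature*, Geom. Dedicata 126 (2007).

[MST] D. Monclair, J.-M. Schlenker, N. Tholozan, *Gromov–Thurston manifolds and anti-de Sitter geometry*, arXiv:2310.12003.

[Q] T. Barbot, F. Bonsante, J. Danciger, W. Goldman, F. Guéritaud, F. Kassel, K. Krasnov, J.-M. Schlenker, A. Zeghib, *Some open questions on anti-de Sitter geometry*, arXiv:1205.6103.

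[Sc] K. Scannell, *3-manifolds which are spacelike slices of flat spacetimes*, Classical Quantum Gravity 18 (2001).

[Th] W. Thurston, *The Geometry and Topology of Three-Manifolds*, Princeton lecture notes.
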